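\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\br}{\bar\rho}
\newcommand{\bp}{\bar p}
\newcommand{\bh}{\bar h}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
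\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Multi-star solutions to the Euler--Poisson equations]
{On existence and uniqueness of multi-star solutions to the Euler--Poisson equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a self-gravitating gas in $\R^3$ with pressure $\rho^\gamma$, $\gamma>\frac43$, surrounded by vacuum. For every hyperbolic solution of the Newtonian $K$-body problem, with arbitrary masses, we construct a classical solution of the Euler--Poisson equations for all large times which converges to $K$ Lane--Emden stars moving along that orbit. The stars have physical vacuum boundaries. The solution is unique among those converging to the same stars in a smooth Lagrangian topology, with no convergence rate assumed. The proof uses a coercive wave system for the velocity, and a Lipschitz bound obtained from time and angular derivatives alone. Uniqueness follows by extracting an integrable convergence rate from the energy of each star.
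\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and formulation of main results}

\subsection{Introduction}

The subject of this paper is the system of Euler--Poisson equations in $\R^3$,
\begin{equation}\label{EP}\tag{EP}
\pa_t\rho+\dv(\rho u)=0,\qquad
\rho(\pa_tu+u\cdot\na u)+\na p+\rho\na\Phi=0,\qquad
\Phi=-U*\rho,
\end{equation}
where $U(y)=|y|^{-1}$ and $p=\rho^\gamma$ with $\gamma>\frac43$. It is the classical model of inviscid gaseous stars \cite{C39}. The gas occupies the moving domain $\{\rho>0\}$, whose boundary is transported by the velocity $u$. We write $h=\frac{\gamma}{\gamma-1}\rho^{\gamma-1}$ for the enthalpy.

The ground states are the \emph{Lane--Emden stars}. For each $M>0$, the potential energy
\begin{equation}\label{U-def}
\cU(\rho)=\frac1{\gamma-1}\int\rho^\gamma\,dy-\frac12\int\rho\,(U*\rho)\,dy
\end{equation}
has a radial, nonincreasing minimizer $\br$ among the nonnegative densities of mass $M$; see \cite{AB71,LY87,R03}. The function $\br$ is continuous, and it is positive exactly on a ball $B=\{|x|<R\}$. Its enthalpy $\bh\in C^2(\overline B)\cap C^\infty(B)$ and its potential $\bar\Phi$ satisfy
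\begin{equation}\label{LE}
\bh+\bar\Phi=\text{const},\qquad \Delta\bh=-4\pi\br\qquad\text{in }B.
\end{equation}
In particular $\bh'(R)<0$, so the enthalpy is comparable to the distance to the boundary. This is the \emph{physical vacuum} condition.

By Galilean invariance, a single star can move with any constant velocity. Several distant stars are expected to move as point masses, according to
\begin{equation}\label{Newton}
\ddot z_k=\sum_{j\ne k}M_j\na U(z_k-z_j),\qquad 1\le k\le K.
\end{equation}
A solution of \eqref{Newton} is \emph{hyperbolic} if the limits of $z_k(t)/t$ as $t\to\infty$ exist and are pairwise distinct. By a \emph{multi-star solution} we mean a solution of \eqref{EP}, defined for all large $t$, such that
\[
\rho(t)-\sum_{k=1}^K\br_k(\cdot-z_k(t))\to0,\qquad
u(t)-\dot z_k(t)\to0\ \text{ on the $k$-th star},
\]
where $\br_k$ is the Lane--Emden star of mass $M_k$. After time reversal, this is the incoming state assumed in the theory of tidal encounters \cite{PT77}. To our knowledge, the existence of such solutions has been open for every $K\ge2$ and every $\gamma>\frac43$.

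Local well-posedness with a physical vacuum was proved for the Euler equations by Coutand and Shkoller \cite{CS12} and by Jang and Masmoudi \cite{JM15}. See \cite{IT24} for an Eulerian theory and \cite{GL16} for the case with gravity. For $\gamma>\frac43$, the stability of Lane--Emden stars is known at the linear level \cite{JM20,LZ22}, and at the nonlinear level conditionally on the existence of the solution \cite{R03,LS09}. These results give no global classical solutions near a star. Sound waves in a bounded inviscid body neither disperse nor dissipate, and each star is continually forced by the tides of the others.

Global classical solutions are known when the gas expands \cite{HJ19,HJL22}. In this regime Parmeshwar \cite{P22} constructed solutions with any number of bodies, each of which expands linearly while its density tends to zero. McCann \cite{M06} constructed uniformly rotating binary stars, which are steady in a rotating frame. For two incompressible bodies, Miao and Shahshahani \cite{MS19} analysed the transfer of orbital energy to the tides up to the closest approach.

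Multi-star solutions are the fluid analogue of multi-solitons of dispersive equations, whose construction backward from the asymptotic state goes back to Merle \cite{M90} and Martel \cite{M05}. For the gravitational Hartree equation, solitons following Newtonian orbits were constructed by Krieger, Martel and Rapha\"el \cite{KMR09} for two bodies, and by Wu \cite{W24} for more. That equation is semilinear, whereas \eqref{EP} is a quasilinear free boundary problem which degenerates at the boundary.

In this paper we construct a multi-star solution along every hyperbolic orbit, for all masses and all $\gamma>\frac43$. We also prove its uniqueness without assuming a convergence rate.

The main difficulty is to obtain high order energy estimates which do not grow at the linear level. Normal derivatives do not commute with the linearized operator, and $\bh$ has in general only finitely many derivatives at the boundary. We therefore commute the equation only with the symmetries of a star, namely time translations and rotations. The Lipschitz bound needed to close the estimates is recovered afterwards from the equation.

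\medskip
\noindent{\bf Notations.}
The objects $\br_k,\bp_k,\bh_k,B_k$ refer to the star of mass $M_k$ centred at the origin. We drop the index $k$ when working on one star, and norms of $K$-tuples are summed over $k$. Set
\[
\alpha=\frac1{\gamma-1}\in(0,3),\qquad d(x)=R-|x|,\qquad\text{so that}\quad
\br\simeq d^\alpha,\quad \bp\simeq d^{\alpha+1}.
\]
For a vector field $w$ and a tensor field $G$ on $B$, let
\[
\|w\|_H^2=\int_B\br|w|^2,\qquad \|G\|_{\bp}^2=\int_B\bp|G|^2,\qquad
\|w\|_V^2=\|w\|_H^2+\|\na w\|_{\bp}^2,
\]
and let $H,V$ be the corresponding spaces. We write $\mean w=M^{-1}\int\br w$ and $w^\perp=w-\mean w$. With $B_x=B(x,d(x)/4)$ and $\beta\ge0$, set
\[
|G|_\beta=\sup_Bd^\beta|G|,\qquad
\|G\|_\beta=\sup_{x\in B}d(x)^\beta\Big(\|G\|_{L^\infty(B_x)}+d(x)^{\frac14}[G]_{C^{1/4}(B_x)}\Big).
\]
Replacing $B_x$ by $2B_x=B(x,d(x)/2)$ gives an equivalent norm. Moreover, $\|G_1G_2\|_\beta\les\|G_1\|_0\|G_2\|_\beta$.

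A rotation $O\in SO(3)$ acts on vector fields by $w\mapsto O^Tw(O\cdot)$ and on matrix fields by $G\mapsto O^TG(O\cdot)O$. Let $\Omega_1,\Omega_2,\Omega_3$ be the generators of this action. They commute with $\na$. We denote by $Z^I$ a product of $|I|$ operators from $\{\pa_t,\Omega_1,\Omega_2,\Omega_3\}$, and set
\[
\cC_n(w)=\sum_{|I|\le n}\big(\|Z^Iw\|_{L^\infty}+\|\na Z^Iw\|_0\big).
\]
Implicit constants depend only on $\gamma$, the masses, the orbit and the number of derivatives.

\subsection{Formulation of main results}

Fix a hyperbolic solution $(z_k)$ of \eqref{Newton}. For large $t$ we have $|z_k-z_j|\ge ct$ for $j\ne k$, and all derivatives of $z_k$ of positive order are bounded. We describe the $k$-th star by a map
\begin{equation}\label{eta}
\eta_k(t,x)=z_k(t)+x+\xi_k(t,x),\qquad x\in B_k,
\end{equation}
and set $\rho\circ\eta_k=\br_k/\det\na\eta_k$ and $u\circ\eta_k=\pa_t\eta_k$. Throughout, $t$ is large, $\|\xi\|_{L^\infty}\le1$ and $\|\na\xi\|_{L^\infty}\le\frac12$. Hence the maps $\eta_k(t)$ are bi-Lipschitz and have disjoint images.

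The continuity equation and the transport of the boundary then hold automatically. With $W(F)=\frac1{\gamma-1}(\det F)^{1-\gamma}$ and $\delta w=w(x)-w(y)$, the momentum equation on each ball reads
\begin{equation}\label{Lag}
\br\,\xi_{tt}-\dv\big(\bp\,W'(\Id+\na\xi)\big)-\br\int_B\na U(\delta\eta)\br(y)\,dy=\br\,\Gamma(\xi).
\end{equation}
The stars are coupled through the tidal field
\begin{equation}\label{Gamma}
\Gamma_k(\xi)(t,x)=\sum_{j\ne k}\int_{B_j}\na U\big(\eta_k(t,x)-\eta_j(t,y)\big)\br_j(y)\,dy-\ddot z_k(t).
\end{equation}

By a \emph{solution} we mean a $K$-tuple $\xi$ which satisfies \eqref{Lag} in distributions and for which $\cC_3(\xi)$ is locally bounded in time. For a solution, $u$ is $C^1$ in $\{\rho>0\}$ and Lipschitz up to the boundary. Since $\na p$ is continuous by the equation, $\rho$ is $C^1$ in $\{\rho>0\}$ as well. Thus $(\rho,u)$ solves \eqref{EP} classically. The identity $h\circ\eta=\bh\,(\det\na\eta)^{1-\gamma}$ gives the physical vacuum condition.

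Our first result is the existence of multi-star solutions.

\begin{theorem}[Existence]\label{Thm-exist}
Let $\gamma>\frac43$, $K\ge2$ and $M_1,\dots,M_K>0$, and let $(z_k)$ be a hyperbolic solution of \eqref{Newton}. For every $n\ge3$ there exist $T,C>0$ and an irrotational solution $\xi$ on $[T,\infty)$ such that
\begin{equation}\label{rate}
\cC_n(\xi)(t)\le Ct^{-2},\qquad \cC_n(\xi_t)(t)\le Ct^{-3}.
\end{equation}
In particular, the corresponding classical solution of \eqref{EP} satisfies
\[
\Big\|\rho(t)^{\gamma-1}-\sum_{k=1}^K\br_k(\cdot-z_k(t))^{\gamma-1}\Big\|_{L^\infty(\R^3)}\le Ct^{-2},
\]
and $|u-\dot z_k|+|\na u|\le Ct^{-3}$ on the $k$-th star.
\end{theorem}

\begin{remark}
$(i)$ The masses and the relative velocities are subject to no size condition, and the monatomic exponent $\gamma=\frac53$ is included. Hyperbolic orbits exist for any distinct limiting velocities; see, e.g., \cite{MV20}.

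$(ii)$ The range $\gamma>\frac43$ is the one in which stars of every mass minimize the energy. For $\frac65<\gamma<\frac43$ they are nonlinearly unstable \cite{J14}.
\end{remark}

Our second result shows that the orbit determines the solution.

\begin{theorem}[Uniqueness]\label{Thm-uniq}
Under the same assumptions, let $\xi$ be any solution, defined for large $t$, such that
\begin{equation}\label{no-rate}
\cC_{200}(\xi)(t)\to0\qquad\text{as }t\to\infty.
\end{equation}
Then $\xi$ coincides for all large $t$ with the solution constructed in Theorem \ref{Thm-exist}.
\end{theorem}

\begin{remark}
$(i)$ Neither a rate nor irrotationality is assumed. The number $200$ is not optimized. The proof also shows that the solution of Theorem \ref{Thm-exist} does not depend on $n$ for large $t$.

$(ii)$ Theorem \ref{Thm-uniq} concerns classical solutions. We do not treat uniqueness among weak solutions, parabolic orbits, or perturbations of the data at a finite time.
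\end{remark}

\subsection{Strategy of the proof}

{\bf Step 1.} The modified equation. The Hessian of $W$ gives no control of the vorticity. We differentiate \eqref{Lag} in time and add a term which vanishes on irrotational flows. The result is a symmetric wave system for $v=\xi_t$, whose principal part is coercive with the weight $\bp$. The underlying identity between gradient and curl is the one used in the energy estimates of \cite{CS12,JM15}. We show that decaying solutions of this system solve \eqref{Lag}.

{\bf Step 2.} Coercivity and energy estimates. Gravity is not a small term. The minimality and nondegeneracy of the star show that the full quadratic form is coercive modulo translations. This gives estimates for $Z^Iv$ with no growth at the linear level. Rotations are commuted through the Newtonian kernel as in \cite{HJ19}.

{\bf Step 3.} Upgradation to Lipschitz bounds. Interior Schauder estimates bound $\na Z^Iv$ by a negative power of $d$. Integrating the equation along rays from the boundary lowers this power by $\frac12$, at the cost of two more derivatives $Z$. After seven steps the gradient is bounded. We keep the intermediate bounds in a graded norm, so that an iteration on $[T,\infty)$ closes without loss of derivatives.

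{\bf Step 4.} Upgradation of the convergence rate. For a solution satisfying \eqref{no-rate}, the energy of each star in its own frame changes only through the work of the tidal field. This yields an integrable rate, which suffices to compare two solutions. The scheme of first improving the convergence and then estimating a difference is used for multi-solitons by Martel \cite{M05} and by Cao, Su and Zhang \cite{CSZ23}.

Step 1 is carried out in Section \ref{Sec-mod}, Step 2 in Section \ref{Sec-energy}, and Steps 3 and 4 in Section \ref{Sec-up}. The main theorems are proved in Section \ref{Sec-proof}. The Appendix contains the weighted inequalities used throughout.

\section{Modified equation and commutators}\label{Sec-mod}

\subsection{Modified equation}

Let $F=\Id+\na\xi$ and $J=\det F$. For a matrix $X$ put $\tilde X=XF^{-1}$. Then
\[
W''(F)[X,Y]=J^{1-\gamma}\big((\gamma-1)\tr\tilde X\tr\tilde Y+\tr(\tilde X\tilde Y)\big).
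\]
Define a symmetric linear map $C_\xi=C(F)$ on matrices by
\[
C_\xi X:Y=J^{1-\gamma}\big((\gamma-1)\tr\tilde X\tr\tilde Y+\tilde X:\tilde Y\big).
\]
It is uniformly positive definite. With $\curl_\eta w=(\curl(w\circ\eta^{-1}))\circ\eta$, we have
\begin{equation}\label{curl-id}
(C_\xi-W''(F))\na w:\na\phi=J^{1-\gamma}\curl_\eta w\cdot\curl_\eta\phi .
\end{equation}
Next, set
\[
\cG_\xi w(x)=\int_B\na^2U(\delta\eta)\,\delta w\,\br(y)\,dy,\qquad
\cM w(x)=\int_B\frac{|\delta w|}{|x-y|^3}\,\br(y)\,dy.
\]
Since $|\cG_\xi w|\les\cM w$, Lemma \ref{Lem-kernel} shows that $\cG_\xi$ maps $V$ to $H$. Exchanging $x$ and $y$ shows that it is symmetric in $H$ and that $\mean{\cG_\xi w}=0$. The modified equation is
\begin{equation}\label{mod}
\cL_\xi v:=\br\,v_{tt}-\dv(\bp\,C_\xi\na v)-\br\,\cG_\xi v=\br\,\pa_t\Gamma(\xi).
\end{equation}
No boundary condition is needed, because $C_c^\infty(B)$ is dense in $V$ by Lemma \ref{Lem-weight}.

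\begin{theorem}[Equivalence of the equations]\label{Thm-equiv}
Let $\xi$ be defined on $[T,\infty)$, with $\cC_3(\xi)$ bounded and tending to zero, and let $v=\xi_t$.

$(i)$ If $\xi$ solves \eqref{Lag}, then $\curl_\eta v=0$ and \eqref{mod} holds.

$(ii)$ Suppose that \eqref{mod} holds, $\|\na^2v\|_{\bp}$ is bounded, $\|\na^2\xi\|_{\bp}\to0$ and $\int_T^\infty\|\na v\|_{L^\infty}dt<\infty$. Then $\xi$ solves \eqref{Lag}.
\end{theorem}

\begin{proof}
$(i)$ The equation gives $\eta_{tt}=-\na(h+\Phi)\circ\eta$, so $F_{tt}F^{-1}$ is symmetric. Hence the Cauchy invariant $F^TF_t-F_t^TF$ is constant in time. It tends to zero, and therefore $\curl_\eta v=0$. Differentiating \eqref{Lag} in time and using \eqref{curl-id} gives \eqref{mod}.

$(ii)$ Let $\br e$ be the left side of \eqref{Lag} minus its right side, and let $\omega=\curl_\eta v$. Then
\begin{equation}\label{e}
e=\eta_{tt}+\na(h+\Phi)\circ\eta,\qquad
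\br\,e_t=\dv\big(\bp\,(C_\xi-W''(F))\na v\big).
\end{equation}
Since $|\na\bp|\les\br$, we have
\[
|e|\les1+d|\na^2\xi|,\qquad |e_t|\les1+d|\na^2\xi|+d|\na^2v|.
\]
Thus $e$ is Lipschitz in time with values in $H$. By \eqref{LE}, the assumptions on $\xi$ and the decay of $\Gamma$, we also have $e\to0$ in $H$.

We view $e$, $e_t$ and $\omega$ as functions on $\eta(t,B)$. By \eqref{curl-id}, the second identity in \eqref{e} becomes $\rho\,e_t=-\curl(p\,\omega)$. Let $\chi$ be a cutoff which vanishes for $d\le s$, equals $1$ for $d\ge2s$, and satisfies $|\na\chi|\les s^{-1}$. The field $\chi p\,\omega$ is in $H^1$ and has compact support, so the first identity in \eqref{e} gives
\[
\int e\cdot\curl(\chi p\,\omega)\,dy=\int\chi p\,\omega\cdot\curl_\eta v_t\,dy.
\]
The term containing $\na\chi$ is $O(\int_{d<2s}\br|e|)$. Letting $s\to0$ we obtain
\[
\int_B\br\,e\cdot e_t\,dx=-\int_B\bp J^{1-\gamma}\omega\cdot\curl_\eta v_t\,dx.
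\]

On the other hand, $L=\na v\,F^{-1}$ satisfies $L_t=\na v_t\,F^{-1}-L^2$, and the antisymmetric part of $L^2$ is $O(|L||\omega|)$. Hence $\omega_t=\curl_\eta v_t+O(|\na v||\omega|)$. It follows that
\[
Y=\int_B\big(\br|e|^2+\bp J^{1-\gamma}|\omega|^2\big)dx
\quad\text{satisfies}\quad |Y'|\les\|\na v\|_{L^\infty}Y.
\]
Since $Y\to0$ and the coefficient is integrable, $Y\equiv0$. In particular $e=0$.
\end{proof}

\subsection{Graded norm, commutators and tidal field}

Fix $N\ge40$ and set
\[
\beta_*=2+\frac\alpha2<\frac72,\qquad
\beta_l=\min\Big\{\beta_*,\frac{(l-N+17)_+}4\Big\},\qquad
b_l=\min\{\beta_l,\beta_*-1\}.
\]
Then $\beta_l=0$ for $l\le N-17$, and $\beta_l=\beta_*$ for $l\ge N-3$. Moreover,
\begin{equation}\label{exponents}
b_l<\alpha+1,\qquad \beta_{l+2}\le\beta_l+\tfrac12,\qquad \beta_{l+2}\le b_l+1.
\end{equation}
The energy norm and the graded norm at time $t$ are
\[
\cE_N(v)=\sum_{|I|\le N}\big(\|Z^Iv\|_V+\|\pa_tZ^Iv\|_H\big),\qquad
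\cX_N(v)=\cE_N(v)+\sum_{|I|\le N-2}\|\na Z^Iv\|_{\beta_{|I|}}.
\]
For source terms we also use
\[
[f]=\sup_{x\in B}d(x)^{\beta_*-\frac34}\|f\|_{L^4(2B_x)}.
\]
Lemmas \ref{Lem-weight} and \ref{Lem-kernel}, together with \eqref{exponents}, give
\begin{align}
\|\cM w\|_H+[\cM w]+[w]&\les\|w\|_V,\label{emb1}\\
|w|_{b_l}+|\cM w|_{b_l}&\les\|w\|_H+|\na w|_{\beta_{l+2}}.\label{emb2}
\end{align}
In particular $\cC_{N-17}(v)\les\cX_N(v)$. In the next two lemmas we assume that
\begin{equation}\label{small}
\ve(t):=\cX_N(\xi)+\cX_N(\xi_t)\le\ve_0,
\end{equation}
where $\ve_0>0$ is a small constant. The field $v$ need not equal $\xi_t$.

\begin{lemma}[Commutators]\label{Lem-comm}
For $|I|\le N$ write
\[
Z^I(C_\xi\na v)=C_\xi\na Z^Iv+S^I,\qquad Z^I(\cG_\xi v)=\cG_\xi Z^Iv+q^I.
\]
Then $\mean{q^I}=0$ and
\begin{align}
\|S^I\|_{\bp}+\|\pa_tS^I\|_{\bp}+\|q^I\|_H+[q^I]&\les\ve\,\cX_N(v),\label{comm1}\\
\|S^I\|_{\beta_l}+|q^I|_{b_l}&\les\ve\,\cX_N(v)\qquad\text{if }|I|\le l\le N-2.\label{comm2}
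\end{align}
\end{lemma}

\begin{proof}
The maps $(\xi,v)\mapsto C_\xi\na v$ and $(\xi,v)\mapsto\cG_\xi v$ commute with time translations and rotations. By the chain rule, $S^I$ and $q^I$ are therefore sums of terms
\begin{align*}
&C^{(m)}(F)[\na Z^{I_1}\xi,\dots,\na Z^{I_m}\xi]\,\na Z^{I_0}v,\\
&\int_B\na^{m+2}U(\delta\eta)[\delta Z^{I_1}\xi,\dots,\delta Z^{I_m}\xi,\delta Z^{I_0}v]\,\br(y)\,dy,
\end{align*}
respectively. Here $m\ge1$, $|I_1|,\dots,|I_m|\ge1$ and $\sum_{i=0}^m|I_i|=|I|$. The integrand in the second line, without the factor $\br(y)$, is antisymmetric in $(x,y)$. This gives $\mean{q^I}=0$.

After one more time derivative, the factors in the first line are of the form $\na Z^{I'}\xi$, $\na Z^{I'}\xi_t$ or $\na Z^{I'}v$ with $|I'|\le N$, and their total order is at most $N+1$. In each product, all factors except one of highest order have order at most $(N+1)/2\le N-17$. These are controlled in $\|\cdot\|_0$. We estimate the remaining factor in $\|\cdot\|_{\bp}$ or in $\|\cdot\|_{\beta_l}$, which proves the bounds for $S^I$.

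In the second line we use $|\delta w|\le\|\na w\|_{L^\infty}|x-y|$ for the factors of lower order. What remains is $\cM$ applied to the highest factor, and \eqref{emb1} and \eqref{emb2} conclude the proof.
\end{proof}

\begin{lemma}[Tidal field]\label{Lem-tide}
Let $\tau=t^{-4}\cX_N(\xi)+t^{-3}\cX_N(\xi_t)$. For $|I|\le N$ and $t$ large,
\begin{equation}\label{tide1}
\|Z^I\pa_t\Gamma(\xi)\|_H\les t^{-4}+\tau,\qquad |\mean{Z^I\pa_t\Gamma(\xi)}|\les\tau .
\end{equation}
If $|I|\le l\le N-2$, then
\begin{equation}\label{tide2}
[Z^I\pa_t\Gamma(\xi)]+|Z^I\pa_t\Gamma(\xi)|_{b_l}\les t^{-3}.
\end{equation}
Moreover $|\Gamma(\xi)|\les t^{-3}$. If $\xi^1$ and $\xi^2$ both satisfy \eqref{small}, then
\begin{equation}\label{tide3}
\|\pa_t\Gamma(\xi^1)-\pa_t\Gamma(\xi^2)\|_H\les t^{-4}\|\xi^1-\xi^2\|_H+t^{-3}\|\xi^1_t-\xi^2_t\|_H .
\end{equation}
\end{lemma}

\begin{proof}
By Newton's theorem for spherical bodies and \eqref{Newton},
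\[
\Gamma_k(0)=\sum_{j\ne k}M_j\big(\na U(z_k-z_j+x)-\na U(z_k-z_j)\big).
\]
Hence $|\Gamma(0)|\les t^{-3}$ and $|Z^I\pa_t\Gamma(0)|\les t^{-4}$. This field is harmonic in $x$ and vanishes at $x=0$. It therefore has zero mean, and so do its derivatives $Z^I$.

Put $\Xi=\xi_k(x)-\xi_j(y)$ and $Y_\lambda=z_k-z_j+x-y+\lambda\Xi$. Then $|Y_\lambda|\gtrsim t$ and
\[
\Gamma_k(\xi)-\Gamma_k(0)=\sum_{j\ne k}\int_0^1\!\!\int_{B_j}\na^2U(Y_\lambda)\,\Xi\,\br_j(y)\,dy\,d\lambda=O(t^{-3}).
\]
Apply $Z^I\pa_t$. Either the distinguished time derivative falls on the factor $\Xi$, or $U$ is differentiated at least three times. In each product we keep the derivative of $\xi$ of highest order and bound the others in $L^\infty$. This bounds $|Z^I\pa_t(\Gamma_k(\xi)-\Gamma_k(0))(x)|$ by a constant times
\[
\sum_{|I'|\le|I|}\Big(t^{-4}\big(|Z^{I'}\xi_k(x)|+\|Z^{I'}\xi\|_H\big)
+t^{-3}\big(|Z^{I'}\pa_t\xi_k(x)|+\|Z^{I'}\xi_t\|_H\big)\Big).
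\]
Now \eqref{tide1} follows, and \eqref{tide2} follows from \eqref{emb1} and \eqref{emb2}. The same computation on the segment from $\xi^2$ to $\xi^1$ gives \eqref{tide3}.
\end{proof}

\section{Coercivity and energy estimates}\label{Sec-energy}

\subsection{Coercivity}

The quadratic form associated with $\cL_\xi$ is
\[
a_\xi(w)=\int_B\bp\,C_\xi\na w:\na w-\int_B\br\,\cG_\xi w\cdot w.
\]
It depends only on $w^\perp$.

\begin{theorem}[Coercivity]\label{Thm-coer}
There exist $c,\ve_1>0$ such that, if $\|\na\xi\|_{L^\infty}\le\ve_1$, then
\[
a_\xi(w)\ge c\,\|w^\perp\|_V^2\qquad\text{for all }w\in V.
\]
\end{theorem}

\begin{remark}
Step 2 below is the known nondegeneracy of the Lane--Emden star; compare \cite{JM20,LZ22}. We include it in order to cover our function space and all $\gamma>\frac43$.
\end{remark}

\begin{proof}
By \eqref{emb1}, $|a_\xi(w)-a_0(w)|\les\|\na\xi\|_{L^\infty}\|w^\perp\|_V^2$. So it suffices to treat $\xi=0$.

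{\bf Step 1. Nonnegativity.} Let $Q(w)=a_0(w)-\|\curl w\|_{\bp}^2$. The density obtained by transporting $\br$ with $\eta$ has potential energy
\begin{equation}\label{U-Lag}
\cU[\eta]=\int_B\bp\,W(\na\eta)\,dx-\frac12\iint_{B\times B}U(\delta\eta)\br(x)\br(y)\,dx\,dy.
\end{equation}
For $w\in C_c^\infty(B)$, identity \eqref{curl-id} shows that $Q(w)=\frac{d^2}{ds^2}\cU[x+sw]\big|_{s=0}$. This is nonnegative because $\br$ is a minimizer.

We compute the same derivative from \eqref{U-def}. The first variation of $\cU$ is constant on $B$ and the mass does not change, so
\begin{equation}\label{Q}
Q(w)=\int_B\frac{\sigma_w^2}{m}-\int\sigma_w\,(U*\sigma_w),\qquad
\sigma_w=-\dv(\br w),\quad m=\frac{\alpha\br}{\bh}\simeq d^{\alpha-1}.
\end{equation}
By Hardy's inequality \eqref{Hardy}, the map $w\mapsto\sigma_w$ is bounded from $V$ to $L^2(m^{-1}dx)\subset L^1$. It is also bounded into $\dot H^{-1}(\R^3)$. By density, \eqref{Q}, $Q\ge0$ and $\int\sigma_w=0$ hold on all of $V$. In particular $a_0\ge0$.

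{\bf Step 2. The kernel of $Q$.} Suppose $Q(w)=0$. Then $w$ is in the kernel of the bilinear form, so $\sigma_w/m-U*\sigma_w$ equals a constant $c_0$ in $B$. Extend $m$ by zero and let $\psi=U*\sigma_w+c_0$. Then
\[
\sigma_w=m\psi,\qquad -\Delta\psi=4\pi m\psi\quad\text{in }\R^3.
\]

Let $\psi_\ell(r)$ be a coefficient of $\psi$ along a spherical harmonic of degree $\ell\ge1$. It is $C^1$, since $m$ is integrable. It is $O(r^\ell)$ at the origin, and it is a multiple of $r^{-\ell-1}$ for $r>R$. By \eqref{LE}, the positive function $\varphi=\bar\Phi'(r)$ solves the radial equation with $\ell=1$. Hence $f=\psi_\ell/\varphi$ satisfies
\[
-(r^2\varphi^2f')'+(\ell(\ell+1)-2)\varphi^2f=0.
\]
We multiply by $f$ and integrate over $(0,\infty)$. The boundary terms vanish, so $f$ is constant if $\ell=1$ and zero if $\ell\ge2$.

The radial part $\psi_0$ is a regular solution of the linearized Lane--Emden equation in $B$. Differentiating the family of solutions $\lambda^2\bh(\lambda^{\alpha-1}x)$ shows that $\psi_0$ is a multiple of $\psi_*=2\bh+(\alpha-1)r\bh'$. The condition $\int\sigma_w=0$ gives $\psi_0'(R)=0$. On the other hand, $R\bh''(R)=-2\bh'(R)$ implies
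\[
\psi_*'(R)=(3-\alpha)\bh'(R)\ne0.
\]
Thus $\psi_0=0$ in $B$. We conclude that $\psi=w_0\cdot\na\bar\Phi$ in $B$ for a constant vector $w_0$. Equivalently, $\sigma_{w-w_0}=0$.

{\bf Step 3. Conclusion.} Suppose $a_0(w)=0$. Then $Q(w)=0$ and $\curl w=0$, so $w-w_0=\na\phi$ for some $\phi$. By \eqref{Hardy}, $\phi\in L^2(m\,dx)$. Approximating $w-w_0$ in $V$ by test fields, we obtain
\[
\int\br\,(w-w_0)\cdot\na\phi=\int\sigma_{w-w_0}\phi=0.
\]
Hence $w$ is constant.

If the theorem failed, there would be $w_j$ with $\mean{w_j}=0$, $\|w_j\|_V=1$ and $a_0(w_j)\to0$. A subsequence converges weakly in $V$ and strongly in $H$ to some $w$. Since $a_0\ge0$, it is weakly lower semicontinuous. So $a_0(w)=0$, and therefore $w=0$. This contradicts
\[
a_0(w_j)\ge\|\na w_j\|_{\bp}^2-C\|w_j\|_V\|w_j\|_H\to1.\qedhere
\]
\end{proof}

\subsection{Energy estimates}

In this subsection we assume that
\begin{equation}\label{integrable}
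\|\na\xi(t)\|_{L^\infty}\to0,\qquad \int_T^\infty\|\na\xi_t\|_{L^\infty}dt\le\ve_0 .
\end{equation}

\begin{theorem}[Energy estimate]\label{Thm-energy}
Let $w\in C^1([T,\infty);V)\cap C^2([T,\infty);H)$ solve
\[
\cL_\xi w=\dv(\bp S)+\br f,
\]
and suppose that $\|w\|_V+\|w_t\|_H+\|S\|_{\bp}\to0$ as $t\to\infty$. If $\ve_0$ is small, then
\begin{equation}\label{energy}
\|w(t)\|_V+\|w_t(t)\|_H\les\int_t^\infty\big(\|S_t\|_{\bp}+\|f\|_H+s|\mean f|\big)ds.
\end{equation}
\end{theorem}

\begin{proof}
Testing with constants gives $\mean w_{tt}=\mean f$, which proves the bound for $\mean w$. Testing with $w_t^\perp$ gives
\[
\frac d{dt}\Big(\frac12\|w_t^\perp\|_H^2+\frac12a_\xi(w)+\int\bp\,S:\na w\Big)
=\frac12(\pa_ta_\xi)(w)+\int\bp\,S_t:\na w+\int\br f\cdot w_t^\perp.
\]
By \eqref{emb1}, $|(\pa_ta_\xi)(w)|\les\|\na\xi_t\|_{L^\infty}\|w^\perp\|_V^2$. Also $\|S(t)\|_{\bp}\le\int_t^\infty\|S_t\|_{\bp}\,ds$. Let $y(t)$ be the supremum of $\|w^\perp\|_V+\|w_t^\perp\|_H$ over $[t,\infty)$. Integrating to infinity and using Theorem \ref{Thm-coer}, we get
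\[
y(t)^2\les\ve_0\,y(t)^2+y(t)\int_t^\infty\big(\|S_t\|_{\bp}+\|f\|_H\big)ds.
\]
The first term on the right is absorbed.
\end{proof}

The following consequence gives both the convergence of our iteration and uniqueness. Set
\[
\mathcal D(w)=\sup_{t\ge T}t^{\frac54}\|w(t)\|_V .
\]

\begin{corollary}[Difference estimate]\label{Cor-diff}
For $i=1,2$, let $\xi^i$ satisfy \eqref{small} and \eqref{integrable} and tend to zero in $V$. Let $v^i\in C^1(V)\cap C^2(H)$ solve \eqref{mod} with $\xi=\xi^i$, and let $\|v^i\|_V+\|v^i_t\|_H\to0$. Suppose that
\[
\|\na v^2\|_{L^\infty}+\|\na v^2_t\|_{L^\infty}\le At^{-3}.
\]
Then, if $T$ is large in terms of $A$,
\[
\mathcal D(v^1-v^2)\le\tfrac12\,\mathcal D(\xi^1_t-\xi^2_t).
\]
\end{corollary}

\begin{proof}
Put $\zeta=\xi^1-\xi^2$. We apply Theorem \ref{Thm-energy} to $\cL_{\xi^1}(v^1-v^2)$, with
\[
S=(C_{\xi^1}-C_{\xi^2})\na v^2,\qquad
f=(\cG_{\xi^1}-\cG_{\xi^2})v^2+\pa_t\Gamma(\xi^1)-\pa_t\Gamma(\xi^2).
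\]
We have $\|S\|_{\bp}+\|S_t\|_{\bp}\les At^{-3}(\|\zeta\|_V+\|\zeta_t\|_V)$. The first term of $f$ has zero mean and is $O(At^{-3}\cM\zeta)$. The rest of $f$ is estimated by \eqref{tide3}. Since $\|\zeta(s)\|_V\le4s^{-1/4}\mathcal D(\zeta_t)$, we obtain
\[
\|(v^1-v^2)(t)\|_V\les(1+A)\int_t^\infty\big(s^{-3}\|\zeta\|_V+s^{-2}\|\zeta_t\|_V\big)ds
\les(1+A)\,t^{-\frac94}\,\mathcal D(\zeta_t).\qedhere
\]
\end{proof}

\section{Upgradation of the regularity and of the convergence rate}\label{Sec-up}

\subsection{Upgradation to Lipschitz bounds}

We now show that, for solutions of the modified equation, the energy controls the whole graded norm.

\begin{theorem}[Control of the graded norm]\label{Thm-Lip}
Let $v$ solve \eqref{mod}. Suppose that at a large time $t$ we have $\cX_N(v)<\infty$ and \eqref{small}, with $\ve_0$ small. Then, at that time,
\begin{equation}\label{Lip}
\cX_N(v)\les\cE_N(v)+t^{-3}.
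\end{equation}
\end{theorem}

The proof rests on the following fixed-time estimate.

\begin{lemma}\label{Lem-ell}
Suppose $\|\na\xi\|_0\le\frac12$. Let $w\in V$ and $\|S\|_{\bp}<\infty$, and assume that $P=C_\xi\na w+S$ satisfies $\dv(\bp P)=\br f$ in $B$. Then
\begin{equation}\label{ell1}
\|\na w\|_{\beta_*}\les\|w\|_V+\|S\|_{\beta_*}+[f].
\end{equation}
If $0\le b\le\beta\le\beta_*$ and $b<\alpha+1$, then also
\begin{equation}\label{ell2}
\|\na w\|_\beta\les\|S\|_\beta+|f|_b+|w|_b+|P|_{b+1}+\sum_{i=1}^3\big(|\Omega_iw|_b+|\Omega_iP|_{b+1}\big).
\end{equation}
\end{lemma}

\begin{proof}
We use the interior Schauder estimate for systems \cite[Chapter 5]{GM12}. If $\mathsf A$ is uniformly positive definite and bounded in $C^{1/4}$, and $\dv(\mathsf A\na w+S)=f$ in the unit ball, then
\[
\|\na w\|_{C^{1/4}(|x|<1/2)}\les\|\na w\|_{L^2}+\|S\|_{C^{1/4}}+\|f\|_{L^4}.
\]
The term $f$ is allowed because it is the divergence of a field in $W^{1,4}\subset C^{1/4}$.

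We divide our equation by $\bp(x)$ and rescale $2B_x$ to the unit ball. The coefficients satisfy these assumptions uniformly in $x$, and $d\,\br/\bp\simeq1$. With $d=d(x)$ we obtain, for every $\beta\in[0,\beta_*]$,
\begin{multline}\label{Schauder}
\|\na w\|_{L^\infty(B_x)}+d^{\frac14}[\na w]_{C^{1/4}(B_x)}\\
\les d^{-\frac32}\|\na w\|_{L^2(2B_x)}+d^{-\beta}\|S\|_\beta+d^{-\frac34}\|f\|_{L^4(2B_x)}.
\end{multline}
The first term on the right is $O(d^{-\beta_*}\|w\|_V)$. This proves \eqref{ell1}.

Let $\Lambda$ be the right side of \eqref{ell2}. By \eqref{Schauder}, it suffices to show that $|\na w|\les\Lambda d^{-\beta}$. For $|x|\le R/2$ this follows from $|\na w|\les|P|+|S|$.

For $r=|x|\ge R/2$ write $x=r\theta$. In this region tangential derivatives are controlled by the $\Omega_i$ and terms of order zero. The equation therefore gives
\[
|\pa_r(r^2\bp\,P\theta)|\les\br|f|+\bp\Big(|P|+\sum_i|\Omega_iP|\Big)\les\Lambda d^{\alpha-b}.
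\]
The right side is integrable in $r$, so $r^2\bp\,P\theta$ has a limit as $r\to R$ for almost every $\theta$. This limit is zero, because $\|P\|_{\bp}<\infty$ while $1/\bp$ is not integrable at $r=R$. Integrating from the boundary, we find $|P\theta|\les\Lambda d^{-b}$.

Finally, $\na w-\pa_rw\otimes\theta$ is a tangential derivative of $w$, and the map $a\mapsto(C_\xi(a\otimes\theta))\theta$ is uniformly positive definite on $\R^3$. Hence
\[
|\na w|\les|P\theta|+|S|+|w|+\sum_i|\Omega_iw|\les\Lambda d^{-\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Lip}]
Applying $Z^I$ to \eqref{mod} gives the equation of Lemma \ref{Lem-ell} with
\begin{equation}\label{commuted}
w=Z^Iv,\quad S=S^I,\quad P=Z^I(C_\xi\na v),\quad
f=w_{tt}-\cG_\xi w-q^I-Z^I\pa_t\Gamma(\xi).
\end{equation}
For $l\le N-2$ set
\[
X_l=\sum_{|I|\le l}\|\na Z^Iv\|_{\beta_l},\qquad \Theta=\cE_N(v)+\ve\cX_N(v)+t^{-3}.
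\]
If $|I|\le N-2$, then $[f]\les\Theta$ by \eqref{emb1}, \eqref{comm1} and \eqref{tide2}. Hence \eqref{ell1} and \eqref{comm2} give $X_{N-2}+X_{N-3}\les\Theta$.

Now let $|I|\le l\le N-4$. We use \eqref{ell2} with $\beta=\beta_l$ and $b=b_l$. By \eqref{emb2}, the fields $w$, $\Omega_iw$, $w_{tt}$ and $\cG_\xi w$ are $O(X_{l+2}+\cE_N(v))$ in the norm $|\cdot|_{b_l}$. The contributions of $S^I$, $q^I$ and the tidal field are $O(\Theta)$, by \eqref{comm2} and \eqref{tide2}.

The fields $P$ and $\Omega_iP$ have the form $C_\xi\na Z^{I'}v+S^{I'}$ with $|I'|\le l+1$. Since $\beta_{l+2}\le b_l+1$, they are $O(X_{l+2}+\Theta)$ in the norm $|\cdot|_{b_l+1}$. Altogether,
\[
X_l\les X_{l+2}+\Theta.
\]
Downward induction on $l$ yields $\cX_N(v)\les\Theta$. For small $\ve_0$ the term $\ve\cX_N(v)$ is absorbed.
\end{proof}

\subsection{Upgradation of the convergence rate}

\begin{theorem}[Integrable rate]\label{Thm-rate}
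Let $\xi$ be a solution satisfying \eqref{no-rate}, and let $v=\xi_t$. Then, for $t$ large,
\[
\cX_{40}(v)\le Ct^{-\frac{21}{16}}.
\]
\end{theorem}

\begin{proof}
We take $N=40$. Condition \eqref{small} holds for large $t$, and $v$ solves \eqref{mod} by Theorem \ref{Thm-equiv}.

{\bf Step 1. A rate in $H$.} For each star consider the energy in its own frame,
\[
E(t)=\tfrac12\|v^\perp\|_H^2+\cU[\eta]-\cU(\br),
\]
with $\cU[\eta]$ as in \eqref{U-Lag}. The star has mass exactly $M$, so minimality gives $E\ge\frac12\|v^\perp\|_H^2$. By \eqref{no-rate}, $E\to0$. We test \eqref{Lag} with $v^\perp$ and use the translation invariance of $\cU$. This gives
\[
|E'|=\Big|\int\br\,\Gamma(\xi)\cdot v^\perp\Big|\les t^{-3}\sqrt E.
\]
Thus $\sqrt E\les t^{-2}$. Testing with constants gives $\mean v_t=\mean{\Gamma(\xi)}=O(t^{-3})$. Since $v\to0$, we conclude that $\|v\|_H\les t^{-2}$.

{\bf Step 2. A rate in the graded norm.} The map $(s,O)\mapsto O^Tv(s,O\cdot)$ on $[t,t+1]\times SO(3)$ has derivatives up to order $199$ bounded in $V$, uniformly for large $t$. Let $\mathsf X$ be $H$ or $V$. The Landau--Kolmogorov interpolation inequality for $\mathsf X$-valued functions gives
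\begin{equation}\label{interp}
\|Z^Iv(t)\|_{\mathsf X}\les\sup_{t\le s\le t+1}\|v(s)\|_{\mathsf X}^{3/4},\qquad |I|\le41,
\end{equation}
because $41/199<1/4$. With $\mathsf X=H$ we get $\|v_{tt}\|_H\les t^{-3/2}$.

Testing \eqref{mod} with $v^\perp$, and using Theorem \ref{Thm-coer} and \eqref{tide1}, we find
\[
\|v^\perp\|_V^2\les\|v\|_H\big(\|v_{tt}\|_H+\|\pa_t\Gamma(\xi)\|_H\big)\les t^{-\frac72}.
\]
Hence $\|v\|_V\les t^{-7/4}$. Now \eqref{interp} with $\mathsf X=V$ gives $\cE_{40}(v)\les t^{-21/16}$, and Theorem \ref{Thm-Lip} completes the proof.
\end{proof}

\section{Proof of main results}\label{Sec-proof}

\subsection{Proof of Theorem \ref{Thm-exist}}

Take $N=n+40$. We call a $K$-tuple $v$ on $[T,\infty)$ \emph{regular} if
\[
\sup_{t\ge T}t^3\big(\|Z^Iv\|_V+\|\na Z^Iv\|_0\big)<\infty\qquad\text{for every }I.
\]
This is a qualitative property, used only to justify the computations. We choose a large constant $A$ below, and then $T$ large in terms of $A$. Let $\tilde v$ be regular, and assume
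\begin{equation}\label{ball}
\cX_N(\tilde v)\le At^{-3}\quad\text{on }[T,\infty).
\end{equation}
Set $\xi(t)=-\int_t^\infty\tilde v\,ds$. Then $\cX_N(\xi)\le At^{-2}$ and $\ve(t)\le2At^{-2}$. So \eqref{small} and \eqref{integrable} hold for large $T$.

{\bf Step 1. The linear problem.} We claim that \eqref{mod}, with this $\xi$, has a regular solution $v$.

Since $V\subset H$ is compact, the form $\|\na w\|_{\bp}^2$ has a complete family of finite dimensional eigenspaces in $H$. They are invariant under rotations, and the lowest one consists of the constants. We use their partial sums as Galerkin spaces. We multiply the source by $\chi(t/T')$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We then solve the Galerkin equations backward, with zero data at $t=2T'$.

Because the Galerkin spaces are invariant, the approximate solutions satisfy the commuted equations
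\begin{equation}\label{ZI}
\cL_\xi Z^Iv=\dv(\bp S^I)+\br\big(q^I+Z^I\pa_t\Gamma(\xi)\big)
\end{equation}
against Galerkin test fields, with the source cut off. The proof of Theorem \ref{Thm-energy} uses only such test fields. All fields $\na Z^I\xi$ are $O(t^{-2})$ in $\|\cdot\|_0$. In the proofs of Lemmas \ref{Lem-comm} and \ref{Lem-tide} we may therefore put every factor involving $\xi$ in $L^\infty$. For every order $j$ this gives
\[
\cE_j(v)(t)\le C_j\int_t^\infty\big(s^{-2}\cE_j(v)+s^{-4}\big)ds.
\]
Here $C_j$ depends on $\tilde v$, but not on $T'$ or on the Galerkin space. Gronwall's inequality yields $\cE_j(v)\le C_j'\,t^{-3}$. A weak limit solves \eqref{mod} and satisfies the same bounds.

Next we apply Lemma \ref{Lem-ell} to \eqref{commuted}. The term $S^I$ contains only derivatives $\na Z^{I_0}v$ with $|I_0|<|I|$. So \eqref{ell1} and induction on $|I|$ give $\|\na Z^Iv\|_{\beta_*}=O(t^{-3})$ for all $I$.

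Suppose that these bounds hold for all $I$ with some exponent $\beta'\le\beta_*$ in place of $\beta_*$. Put $\beta=(\beta'-\frac12)_+$ and $b=\min\{\beta,\beta_*-1\}$. By Lemmas \ref{Lem-weight} and \ref{Lem-kernel}, all terms on the right of \eqref{ell2} other than $\|S^I\|_\beta$ are $O(t^{-3})$. Induction on $|I|$ then gives the bounds with exponent $\beta$. After at most seven such steps the exponent is zero. Hence $v$ is regular.

{\bf Step 2. Uniform bounds.} Apply Theorem \ref{Thm-energy} to \eqref{ZI} for $|I|\le N$. In Lemma \ref{Lem-tide} we have $\tau\le2At^{-6}$. Together with \eqref{comm1} and $\mean{q^I}=0$, this gives
\[
\cE_N(v)(t)\les\int_t^\infty\big(As^{-2}\cX_N(v)+s^{-4}+As^{-5}\big)ds.
\]
The number $\mu=\sup_{t\ge T}t^3\cX_N(v)$ is finite by Step 1. By Theorem \ref{Thm-Lip},
\[
\mu\le C_0+C_0AT^{-1}(\mu+1),
\]
where $C_0\ge1$ does not depend on $A$, $T$ or $\tilde v$. We take $A=4C_0$ and $T\ge2C_0A$. Then $\mu\le A$, so $v$ satisfies \eqref{ball}.

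We also need second derivatives in space. Suppose that $\|\na^2\xi\|_{\bp}\le1$. We have $\dv(\bp\,C_\xi\na v)=\br f$ with $\|f\|_{L^\infty}+\|\na v\|_{L^\infty}\les At^{-3}$. The usual difference quotient estimate gives
\[
\|\na^2v\|_{L^2(B_x)}\les\|\na v\|_{L^\infty}\|\na^2\xi\|_{L^2(2B_x)}
+d(x)^{-1}\big\||\na v|+|f|\big\|_{L^2(2B_x)}.
\]
We square, multiply by $d(x)^{\alpha+1}$ and sum over a Whitney covering. Since $d^{\alpha-1}$ is integrable, we obtain
\begin{equation}\label{H2}
\|\na^2v\|_{\bp}\le CAt^{-3}.
\end{equation}
For large $T$, the next displacement $-\int_t^\infty v\,ds$ again satisfies $\|\na^2\xi\|_{\bp}\le1$.

{\bf Step 3. Convergence.} Starting from $v^0=0$, let $v^{j+1}$ be the solution obtained from $\tilde v=v^j$. All iterates satisfy \eqref{ball} and \eqref{H2}. By Corollary \ref{Cor-diff}, they converge in the norm $\mathcal D$ to some $v$. By weak compactness, $v$ satisfies \eqref{ball} and \eqref{H2} for almost every $t$. Put $\xi=-\int_t^\infty v\,ds$.

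The uniform bounds and the Arzel\`a--Ascoli theorem show that, at each time, the iterates and their displacements converge uniformly on $B$. Their gradients converge boundedly and locally uniformly. By dominated convergence, $v=\xi_t$ solves \eqref{mod}.

Theorem \ref{Thm-equiv}$(ii)$ shows that $\xi$ solves \eqref{Lag}, and part $(i)$ shows that it is irrotational. Since $\cC_{N-17}\les\cX_N$, we have \eqref{rate}. The Eulerian estimates follow from \eqref{rate}, the identities $h\circ\eta=\bh J^{1-\gamma}$ and $u\circ\eta=\dot z+v$, and the Lipschitz continuity of $\bh$ extended by zero. \hfill$\square$

\subsection{Proof of Theorem \ref{Thm-uniq}}

Let $\xi^1$ be a solution satisfying \eqref{no-rate}, and let $\xi^2$ be the solution just constructed. By Theorem \ref{Thm-equiv}, $v^i=\xi^i_t$ solves \eqref{mod} with $\xi=\xi^i$. By Theorem \ref{Thm-rate},
\[
\|v^1\|_V+\|\na v^1\|_{L^\infty}\le Ct^{-\frac{21}{16}},
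\]
and $\frac{21}{16}>\frac54$. Hence, with $N=40$ and $T$ large, all assumptions of Corollary \ref{Cor-diff} hold and $\mathcal D(v^1-v^2)$ is finite. The corollary gives
\[
\mathcal D(v^1-v^2)\le\tfrac12\,\mathcal D(v^1-v^2).
\]
So $v^1=v^2$ on $[T,\infty)$. Both displacements tend to zero, and therefore $\xi^1=\xi^2$ there. \hfill$\square$

\section{Appendix}

We collect here the weighted inequalities used above.

\begin{lemma}[Weighted inequalities]\label{Lem-weight}
For $w\in H^1_{\rm loc}(B)$,
\begin{equation}\label{Hardy}
\int_Bd^{\alpha-1}|w|^2\les\|\na w\|_{\bp}^2+\int_{|x|<R/2}|w|^2.
\end{equation}
The space $C_c^\infty(B)$ is dense in $V$, the embedding $V\subset H$ is compact, and $[w]\les\|w\|_V$. Moreover,
\[
|w|_b\les\|w\|_H+|\na w|_\beta
\]
if $b>0$ and $\beta\le b+1$, or if $b=0$ and $\beta<1$.
\end{lemma}

\begin{proof}
For $g$ vanishing for large $s$, the classical Hardy inequality reads
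\[
\int_0^\infty s^{\alpha-1}g^2\,ds\le\frac4{\alpha^2}\int_0^\infty s^{\alpha+1}(g')^2\,ds.
\]
Applying it along rays, after cutting off near the origin, gives \eqref{Hardy}.

If $w\in V$ is cut off at distance $s$ from the boundary, the term containing the gradient of the cutoff is $O(\int_{d<2s}d^{\alpha-1}|w|^2)$, which tends to zero. This proves density. Compactness follows from Rellich's theorem and $\int_{d<s}\br|w|^2\les s\|w\|_V^2$. The Sobolev inequality on $2B_x$ gives
\[
d^{-\frac34}\|w\|_{L^4(2B_x)}\les d^{-\frac32}\|w\|_{L^2(2B_x)}+d^{-\frac12}\|\na w\|_{L^2(2B_x)}
\les d^{-\frac{3+\alpha}2}\|w\|_V,
\]
so $[w]\les\|w\|_V$. The last estimate follows by integration along rays.
\end{proof}

\begin{lemma}[Newtonian kernel]\label{Lem-kernel}
We have $\|\cM w\|_H+[\cM w]\les\|w\|_V$. If $0\le b<\alpha+1$, then
\[
|\cM w|_b\les|w|_b+|\na w|_{b+1}.
\]
\end{lemma}

\begin{proof}
{\it $(i)$ The bound in $H$.} Since $|x-y|^{-2}$ is integrable, the Cauchy--Schwarz inequality gives
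\[
\|\cM w\|_H^2\les\iint\frac{|\delta w|^2}{|x-y|^4}\,\br(x)\br(y)\,dx\,dy.
\]
Let $d_+$ and $d_-$ be the larger and the smaller of $d(x)$ and $d(y)$. The region $|x-y|\ge d_+$ contributes $O(\int d^{\alpha-1}|w|^2)$, which is controlled by \eqref{Hardy}.

In the region $|x-y|\le d_+$, put $\kappa=\min\{\alpha,1\}$ and $x_s=(1-s)x+sy$. Since $d$ is concave, $d(x_s)\ge d_-$ and $d(x_s)\ge s(1-s)d_+$. Therefore
\[
\br(x)\br(y)\les d_-^\alpha\,d_+\,|x-y|^{\kappa-1}\le\frac{d(x_s)^{\alpha+1}}{s(1-s)}\,|x-y|^{\kappa-1}.
\]
We use $|\delta w|\le|x-y|\int_0^1|\na w(x_s)|\,ds$, Minkowski's inequality, and the variables $(x_s,x-y)$. The square root of the contribution of this region is then at most a constant times
\[
\int_0^1\frac{ds}{\sqrt{s(1-s)}}\;\Big(\int_{|z|\le R}|z|^{\kappa-3}dz\Big)^{\frac12}\|\na w\|_{\bp}\les\|\na w\|_{\bp}.
\]

{\it $(ii)$ The local $L^4$ bound.} Fix $x_0$ and let $d_0=d(x_0)$. For $x\in2B_{x_0}$ we split the integral defining $\cM w(x)$ at $|x-y|=d_0/8$. If $|z|\le d_0/8$, interpolation between $L^2$ and $L^6$ and the Sobolev--Poincar\'e inequality give
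\[
\|w(\cdot+z)-w\|_{L^4(2B_{x_0})}\les|z|^{\frac14}\|\na w\|_{L^2(B(x_0,3d_0/4))}.
\]
By Minkowski's inequality, the near part is $O(d_0^{1/4-(\alpha+1)/2}\|w\|_V)$ in $L^4(2B_{x_0})$. In the far part $\br(y)\les|x-y|^\alpha$, so that part is pointwise $O(|w(x)|+d_0^{-3/2}\|w\|_H)$. Together with $[w]\les\|w\|_V$, these bounds give $[\cM w]\les\|w\|_V$.

{\it $(iii)$ The pointwise bound.} Normalize $|w|_b+|\na w|_{b+1}=1$. The region $|x-y|\le d(x)/2$ contributes $O(d(x)^{-b})$. On a dyadic shell $|x-y|\simeq\lambda\ge d(x)/2$ we have $d(y)\les\lambda$. We use $|\delta w|\le d(x)^{-b}+d(y)^{-b}$ and $\alpha-b>-1$. The shell then contributes
\[
O\big(\lambda^\alpha d(x)^{-b}+\lambda^{\alpha-b}\big)=O\big(\lambda^\alpha d(x)^{-b}\big).
\]
Summing over dyadic $\lambda\les R$ completes the proof.
\end{proof}

\end{document}
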